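\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.2in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\newtheorem{remark}[thm]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Fp}{\mathbb{F}_p}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\BPn}{BP\langle n\rangle}
\newcommand{\BPG}{BP^{(\!(G)\!)}\langle m\rangle}
\newcommand{\MUG}{MU^{(\!(G)\!)}}
\newcommand{\lra}{\longrightarrow}
\newcommand{\sm}{\wedge}
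\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Thick}{Thick}
\DeclareMathOperator*{\holim}{holim}
\newcommand{\Syn}{\mathrm{Syn}}
\newcommand{\Stable}{\mathrm{Stable}}

\begin{document}
\title{Gorenstein duality and the Hahn--Wilson conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Gorenstein duality, fp-spectrum, truncated Brown--Peterson spectrum, synthetic spectrum}
\thanks{2020 {\it Mathematics Subject Classification}: 55P42, 55N22, 55T15, 55U20, 13H10.}

\begin{abstract}
We prove the Hahn--Wilson conjecture for synthetic spectra, at every prime and every height, and use it to characterize the spectra which are finitely built from $\BPn$.
\end{abstract}

\maketitle
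\tableofcontents

\section{Introduction}

We characterize the cohomology theories that can be built from finitely many copies of $\BPn$. Fix a prime $p$ and an integer $n\geq 0$. Let $B$ be the $p$-completion of $\BPn$, formed with any choice of generators, and put
$$I=(p,v_1,\ldots,v_n),\qquad D=|v_1|+\cdots+|v_n|.$$
By a \emph{finite $B$-complex} we mean a spectrum with a finite filtration whose quotients are suspensions of $B$. The simplest form of the result is that a bounded below $p$-complete spectrum $Z$ is a finite $B$-complex whenever the group
$$\Ext^{*,*}_{BP_*BP}\big(BP_*,\ BP_*/I\otimes^L_{BP_*}BP_*Z\big)$$
is finite. The condition becomes necessary as well as sufficient if the Adams--Novikov filtration of $Z$ may be replaced by an arbitrary synthetic lift.

The question arises from duality. Davis and Greenlees \cite{DG} deduce from the Gorenstein property of the coefficient ring that
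$$B^*(X)\cong B_*(\Sigma^{D+n+1}X)^\vee$$
when $B_*(X)$ is torsion, and they give a similar Universal Coefficient Theorem for topological modular forms. The general setting for such theorems is due to Mahowald and Rezk \cite{MR}. A bounded below $p$-complete spectrum $Z$ has \emph{fp-type $\leq n$} if $\pi_*(F\sm Z)$ is finite for a finite spectrum $F$ of type $n+1$, and each such theory has a dual theory of the same kind. Hahn and Wilson conjectured that the spectra of fp-type $\leq n$ form the thick subcategory $\Thick(B)$ \cite[Conjecture 1.1]{LP}, in which case all these dualities would come from the one for $B$.

Lee and Pstr\k{a}gowski \cite{LP} proved the conjecture for $n=1$, and proved a $K(n)$-local analogue for all $n$. A recent preprint \cite{OAIcounter} gives a counterexample for $n=2$ and $p$ large. This leaves the problem of saying what $\Thick(B)$ is when $n\geq 2$, and of deciding whether the theories that occur in nature belong to it.

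Our answer is that the conjecture is true once the finiteness is asked of an $E_2$-term rather than of its abutment. The definition of fp-type makes sense for $MU$-synthetic spectra, with the quotient of the sphere by $(\tau,p,v_1,\ldots,v_n)$ in place of $F$. We prove the following for all $p$ and $n$ (Theorems \ref{thm:syn} and \ref{thm:spectra}).

\begin{quote}
\emph{A synthetic spectrum has fp-type $\leq n$ if and only if it has a finite filtration whose quotients are bigraded suspensions of the synthetic analogue of $B$. A spectrum is a finite $B$-complex if and only if it is the realization of a synthetic spectrum of fp-type $\leq n$, and it lies in $\Thick(B)$ if and only if it is a retract of such a realization.}
\end{quote}

The criterion can be checked in practice. In Section \ref{sec:theories} we deduce the original conjecture for all $MU$-modules, and for the connective higher real $K$-theories, which answers a question of Carrick and Hill \cite{CH}. Given the finite generation theorem of \cite{OAIfinite}, we also find that at large primes the connective cover of the $K(n)$-local sphere is a finite $B$-complex. For $n=1$ this is the familiar construction of the image of $J$ from connective $K$-theory.

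The proof rests on the fact that the Gorenstein degree $D$ is less than $|v_{n+1}|$. A synthetic spectrum of fp-type $\leq n$ can be cut into finitely many pieces whose reductions modulo $(\tau,I)$ lie in a window of internal degrees of width $D$, much as in Beilinson's description of sheaves on projective space \cite{Beilinson}. Local duality shows that within such a window there are no higher extensions between copies of $B$ (Section \ref{sec:koszul}). The main step is to pass from this to a vanishing theorem for maps into $B$ from an arbitrary piece, before knowing that the piece is built from $B$ (Section \ref{sec:comodules}). We can then remove copies of $B$ one at a time, in order of cohomological degree (Section \ref{sec:syn}). The counterexample of \cite{OAIcounter} is made from a periodic complex, for which no such order is available.

\section{A Koszul complex over a Gorenstein ring}
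\label{sec:koszul}

This section is commutative algebra. Let $k=\Fp$ and $S=k[v_1,\ldots,v_n]$ with $|v_i|=2p^i-2$, and let $\fm=(v_1,\ldots,v_n)$. Gorenstein duality for $S$ states that
\begin{equation}\label{eq:gor}
H^*_\fm(S)=H^n_\fm(S)\cong\Sigma^{-D}\Hom_k(S,k).
\end{equation}
In particular the local cohomology lies in degrees $\leq -D$.

\begin{defn}\label{defn:K}
Let $K=S[t_1,t_2,\ldots]\otimes\Lambda(\lambda_{n+1},\lambda_{n+2},\ldots)$ be the Koszul complex with
$$d\lambda_j=\rho_j:=\sum_{i=1}^n v_it_{j-i}^{p^i}.$$
Here $t_j$ and $\lambda_j$ have degree $2p^j-2$. We also give them \emph{weight} $p^j$, and give $S$ weight $0$. The part $K_w$ of weight $w$ is a finite complex of finitely generated free $S$-modules, and we write $K_w^*=\Hom_S(K_w,S)$ for the dual cochain complex.
\end{defn}

\begin{prop}\label{prop:koszul}
For all $w$ and all $c\geq1$, the module $H^c(K_w^*)$ is zero in degrees $\geq -D$.
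\end{prop}

\begin{remark}
This is a form of the vanishing line used by Angeltveit--Lind \cite{AL} and Lee \cite{Lee} to prove uniqueness of $\BPn$, and the weight grading is the one they use. Their statements concern odd classes and, for general $n$, odd primes. We need all $c$ and all $p$, and give a different argument.
\end{remark}

For $n=0$ the proposition is clear, so suppose $n\geq1$. We work with graded vector bundles on $U=\Spec(S)\setminus\{\fm\}$, and write $\cO$ for the structure sheaf. Say that a bundle has \emph{level $\leq d$} if it has a finite filtration by subbundles in which each quotient has a finite left resolution by free $\cO$-modules on generators of degree $\leq d$. Levels add under tensor products. By \eqref{eq:gor}, if $\cF$ has level $\leq d$ then
\begin{equation}\label{eq:level}
H^c(U;\cF)\text{ lies in degrees }\leq d-D\text{ for all }c\geq1.
\end{equation}

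For a bundle $\cF$ let $T(\cF)=\bigoplus_eT^e(\cF)$ be the symmetric algebra modulo the $p$th powers of sections of $\cF$. For $j\geq1$ consider the free $\cO$-modules
$$\cG_j=\cO\{t_i^{p^{j-i}}\mid 1\leq i\leq j\},\qquad
\cR_j=\cO\{\rho_i^{p^{j-i}}\mid n<i\leq j\}.$$
Since $\rho_i$ is an additive polynomial, there is an evident map $\cR_j\to\cG_j$. Let $\cL_j$ be its cokernel, and let $\cE_w$ be the weight $w$ part of $\cE=\cO[t_1,t_2,\ldots]/(\rho_{n+1},\rho_{n+2},\ldots)$.

\begin{lemma}\label{lem:pbw}
The sheaves $\cL_j$ and $\cE_w$ are vector bundles, $\cL_j$ has rank $\min(j,n)$, and $K_w|_U$ is a resolution of $\cE_w$. The bundle $\cE_w$ has a finite filtration with quotients $\bigotimes_jT^{e_j}(\cL_j)$, where $\sum_je_jp^j=w$.
\end{lemma}

\begin{proof}
At a point of $U$, let $v_h$ be the first nonzero coordinate. There $\rho_j$ is the sum of $v_ht_{j-h}^{p^h}$ and a polynomial in earlier variables. Hence on each fibre the $\rho_j$ form a regular sequence and $\cR_j\to\cG_j$ is injective. This proves the first sentence.

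Filter $\cO[t_1,t_2,\ldots]$ increasingly by the sum of the $p$-adic digits of the exponents. The associated graded algebra is $\bigotimes_jT(\cG_j)$, so for the quotient filtration on $\cE$ we have a surjection $\bigotimes_jT(\cL_j)\to\gr\cE$. The ranks of the two sides in each weight are the coefficients of the two sides of the identity
$$\prod_{j\geq1}\left(\frac{1-x^{p^{j+1}}}{1-x^{p^j}}\right)^{\min(j,n)}=\prod_{j=1}^n\frac1{1-x^{p^j}}.$$
On an integral scheme, a surjection from a vector bundle to a sheaf of the same rank is an isomorphism.
\end{proof}

\begin{lemma}\label{lem:negative}
If $e\geq1$ then the dual bundle $T^e(\cL_j)^*$ has level $\leq-1$.
\end{lemma}

\begin{proof}
The algebra $T(\cG_j)$ is locally free over $T(\cR_j)$, and $T(\cL_j)=T(\cG_j)\otimes_{T(\cR_j)}\cO$. Now $T(\cR_j)$ is a tensor product of algebras $\cO[x]/(x^p)$, so we may resolve $\cO$ over it by the tensor product of the periodic resolutions with maps $x$ and $x^{p-1}$. All generators of $\cG_j$ and $\cR_j$ have degree $\leq2p^j$. Tensoring the resolution with $T(\cG_j)$ and taking the part of polynomial degree $f$, we see that $T^f(\cL_j)$ has level $\leq2p^jf$.

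Let $m=\min(j,n)$. The algebra $T(\cL_j)$ has Poincar\'e duality, with top piece $T^{m(p-1)}(\cL_j)\cong(\det\cL_j)^{p-1}$. Therefore
$$T^e(\cL_j)^*\cong T^{m(p-1)-e}(\cL_j)\otimes(\det\cL_j)^{1-p}.$$
Since $|\rho_i|=|t_i|$, the line bundle $\det\cL_j$ is free on a generator of degree $\sum_{i=1}^m2p^j(1-p^{-i})$. Thus $T^e(\cL_j)^*$ has level at most
$$2p^j\big(m(p-1)-e\big)-2p^j\big(m(p-1)-1+p^{-m}\big)=2p^j(1-e-p^{-m}),$$
which is a negative integer.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:koszul}]
Since $K_0=S$ we may suppose $w>0$. The generators of $K_w^*$ then have negative degree, so by \eqref{eq:gor} its local cohomology vanishes in degrees $\geq-D$. In these degrees we therefore have $H^c(K_w^*)\cong H^c(U;\cE_w^*)$. By Lemmas \ref{lem:pbw} and \ref{lem:negative} the bundle $\cE_w^*$ has level $\leq-1$, and \eqref{eq:level} completes the proof.
\end{proof}

\section{Consequences for comodules}
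\label{sec:comodules}

\subsection{The stable category}
Let $\Stable$ be Hovey's stable category of graded $BP_*BP$-comodules \cite{HoveyComod}, regarded as a symmetric monoidal $\infty$-category. We write $\Sigma^u$ for the internal shift and $[s]$ for the homological one. The shifts of $BP_*$ are compact generators, and we put $H^{s,u}(Y)=[\Sigma^uBP_*,Y[s]]$. For a comodule this is the usual group $\Ext^{s,u}$.

The forgetful functor to the derived category of $BP_*$ has a right adjoint $Q\mapsto BP_*BP\otimes Q$, which satisfies the projection formula.

Let $A=BP_*/p$, and let $\cC$ be the $k$-linear category of $A$-modules in $\Stable$. For the rest of the section tensor products are over $A$, and $\Hom$ denotes the graded mapping complex of $\cC$, with cohomology $\Ext^{c,u}(Y,Y')=[\Sigma^uY,Y'[c]]$. We call $c$ the cohomological degree and $u$ the degree. We regard $S$ as the quotient $A/(v_{n+1},v_{n+2},\ldots)$, and define
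$$\cB=BP_*BP\otimes_{BP_*}S,\qquad J=(v_1,\ldots,v_n)\subseteq A,\qquad V=A/J.$$
Thus $\cB=BP_*(B)/p$, and $V$ is obtained from $A$ by coning off $v_1,\ldots,v_n$ in turn. It follows that
\begin{equation}\label{eq:cells}
\begin{gathered}
\text{the cofibre of }Y\to V\otimes Y\text{ is a finite extension}\\
\text{of objects }\Sigma^uY[s]\text{ with }0<u\leq D.
\end{gathered}
\end{equation}

\begin{defn}
For $Y$ in $\cC$ let $N^{s,u}(Y)=H^{s,u}(V\otimes Y)$. We say $Y$ is \emph{narrow} if the total group $N(Y)$ is finite, and the degrees $u$ occurring in it differ by at most $D$.
\end{defn}

\begin{example}
The object $\overline{\cB}=V\otimes\cB$ is the extended comodule on $k$. Hence $N(\cB)=k$, in bidegree $(0,0)$.
\end{example}

The aim of this section is the following vanishing theorem.

\begin{prop}\label{prop:vanishing}
Suppose that $Y$ is narrow, that $N^{s,*}(Y)=0$ for $s<0$, and that $N^{0,0}(Y)\neq0$. Then
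\begin{enumerate}
\item $\Ext^{c,u}(Y,\cB)=0$ for $c\geq1$ and $u\geq0$, and
\item there is a map $Y\to\cB$ which is surjective on $N$.
\end{enumerate}
\end{prop}

\subsection{The algebra of operations}
The powers of $J$ form a filtered commutative algebra in $\cC$. Taking maps of modules over it, we obtain a filtered algebra $\cD=\Hom(\cB,\cB)$ and a filtered left $\cD$-module $M=\Hom(Y,\cB)$, with
$$F^rM=\Hom(Y,J^r\otimes\cB)\simeq\RHom_A(Y,\fm^r)\qquad(r\geq0)$$
and similarly for $\cD$. On the right $Y$ is regarded just as a complex of $A$-modules, and $\fm^r\subseteq S$. The connectivity of $\fm^r$ tends to infinity, so the filtrations are complete.

We will need strict models. Filtered complexes are graded complexes over a polynomial ring in one variable, so by rectification \cite[4.1.8.4 and 4.3.3.17]{HA} we may represent $\cD$ and $M$ by a differential graded algebra and module, filtered by subcomplexes, with $F^r\cdot F^{r'}\subseteq F^{r+r'}$. We replace these by their completions.

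\begin{lemma}\label{lem:operations}
Let $c\geq1$.
\begin{enumerate}
\item $H^c(\gr^r\cD)$ is zero in degrees $\geq-D$ if $r<c$, and in degrees $\geq0$ if $r=c$.
\item In the spectral sequence of the filtered complex $\cD$, with $E_1=H^*(\gr\cD)$, the $E_2$-term is zero in bidegree $(c,u)$ for $u\geq-D$.
\end{enumerate}
\end{lemma}

\begin{proof}
The $A$-module $\cB$ has a free resolution by the Koszul complex of the elements $\eta_R(v_j)$ of $A[t_1,t_2,\ldots]$ with $j>n$. By \cite[4.3.1]{Ravenel}, and after rescaling the generators by units if necessary,
$$\eta_R(v_j)\equiv\sum_{i=1}^jv_it_{j-i}^{p^i}\pmod{(v_1,v_2,\ldots)^2},\qquad t_0=1.$$
Tensoring the resolution with $S$ thus gives a complex $K'$ with the same terms as $K$, whose differential agrees with that of $K$ modulo $\fm^2$. We have $F^r\cD\simeq\Hom_S(K',\fm^r)$, and so $(E_1,d_1)=\bigoplus_wK_w^*$. Part (2) is now Proposition \ref{prop:koszul}.

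A basis element of $H^c(\gr^r\cD)$ is a product of $r$ of the variables $v_1,\ldots,v_n$ with the dual of a monomial containing $c$ of the $\lambda_j$. Its degree is at most $r|v_n|-c|v_{n+1}|$. Part (1) follows since $|v_{n+1}|>D\geq|v_n|$.
\end{proof}

\subsection{A model of finite rank}
Suppose $N(Y)$ is finite, with a basis $e_1,\ldots,e_m$ of bidegrees $(s_i,u_i)$.

\begin{lemma}\label{lem:model}
There is a differential graded $\cD$-module $P$, free as a graded module on generators $y_i$ of bidegree $(-s_i,-u_i)$ and filtration $0$, and a filtered quasi-isomorphism $\phi\colon P\to M$. Writing the differential as $\delta y_i=\sum_ja_{ij}y_j$, we have the following.
\begin{enumerate}
\item $a_{ij}\in F^1\cD$ unless $u_j<u_i$.
\item A cocycle congruent to $y_i$ modulo $F^1P+\sum_{u_j<u_i}\cD y_j$ represents a map $Y\to\Sigma^{u_i}\cB[-s_i]$ which is nonzero on $e_i$.
\end{enumerate}
\end{lemma}

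\begin{proof}
We first work modulo $F^1$. Put $\overline Y=V\otimes Y$, so that $\overline{\cD}=\gr^0\cD$ is $\Hom_V(\overline{\cB},\overline{\cB})$ and $\gr^0M=\Hom_V(\overline Y,\overline{\cB})$.

The group $H^{*,u}(V)$ is zero for $u<0$, and is $k$ for $u=0$. Cellularization with respect to the objects $\Sigma^{u'}V[s]$ with $u'\geq u$ therefore gives each $V$-module a Postnikov tower indexed by the degree $u$. If a $V$-module has $H^{*,*}$ in a single degree, then a choice of basis identifies it with a sum of shifts of the bottom Postnikov section of $V$. In particular that section is $\overline{\cB}$. Hence $\overline Y$ has a finite tower whose $u$th layer is $\bigoplus_{u_i=u}\Sigma^{u_i}\overline{\cB}[-s_i]$.

Applying $\Hom_V(-,\overline{\cB})$, we obtain a finite semifree $\overline{\cD}$-module $\overline P$ on generators $y_i$ and a quasi-isomorphism $\overline P\to\gr^0M$. The differential of $y_i$ involves only those $y_j$ with $u_j<u_i$. Modulo these, $y_i$ represents the projection of the cover $\overline Y_{\geq u_i}$ onto the summand corresponding to $e_i$. Thus (1) and (2) will hold for any lift of these data. Moreover the map
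\begin{equation}\label{eq:gr}
\gr^r\cD\otimes_{\overline{\cD}}\overline P\lra\gr^rM=\Hom_V(\overline Y,J^r/J^{r+1}\otimes\cB)
\end{equation}
is a quasi-isomorphism for each $r$. Indeed it is given by composition, which is a transformation of exact functors of $\overline Y$ and is an equivalence for $\overline Y=\overline{\cB}$.

Let $P$ be the free graded $\cD$-module on the $y_i$. Lift the data arbitrarily to a derivation $\delta$ of $P$ and a linear map $\phi\colon P\to M$. Suppose that the linear maps $\delta^2$ and $\psi=d\phi-\phi\delta$ take values in $F^r$, as they do for $r=1$. They then define elements of the source and target of
$$\phi_*\colon\Hom_{\overline{\cD}}(\overline P,\gr^rP)\lra\Hom_{\overline{\cD}}(\overline P,\gr^rM),$$
which is a quasi-isomorphism by \eqref{eq:gr}. The element $\delta^2$ is a cocycle, and $d\psi+\psi\delta=-\phi\delta^2$, so $\delta^2$ is a coboundary. After altering $\delta$ by a linear map into $F^rP$ we may therefore suppose that $\delta^2$ takes values in $F^{r+1}$.

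Now $\psi$ is a cocycle, so modulo $F^{r+1}$ it has the form $\phi\beta+d\gamma-\gamma\delta$, where $\beta$ and $\gamma$ take values in $F^r$ and $\beta$ is a cocycle modulo $F^{r+1}$. Replacing $\delta$ by $\delta+\beta$ and $\phi$ by $\phi-\gamma$ puts both errors in $F^{r+1}$. These corrections converge. The limit $\phi$ is a quasi-isomorphism on each $\gr^r$, and hence a quasi-isomorphism by completeness.
\end{proof}

The lemma does not say that $M$ is finitely built from $\cD$, since the matrix $(a_{ij})$ need not be triangular for any ordering of the generators. To control it we use narrowness.

\subsection{Improving the differential}
Put $\epsilon=1/(D+1)$. If $a\in\cD$ has degree $u$ and lies in $F^r$ but not $F^{r+1}$, define its \emph{order} to be
$$\ord(a)=r-\epsilon u\in\epsilon\Z,$$
and put $\ord(0)=\infty$. Then $\ord(da)\geq\ord(a)$ and $\ord(ab)\geq\ord(a)+\ord(b)$. The entry $a_{ij}$ has degree $u_j-u_i$ and cohomological degree
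$$c_{ij}=1-s_i+s_j.$$

\begin{lemma}\label{lem:gauge}
If $Y$ is narrow, the generators in Lemma \ref{lem:model} can be chosen so that $\ord(a_{ij})>c_{ij}$ for all $i$ and $j$.
\end{lemma}

\begin{proof}
This is a gauge argument of the kind used in deformation theory \cite{GM}. Each entry has degree between $-D$ and $D$. For an element of such a degree, having positive order means lying in $F^1$ or having negative degree. Thus Lemma \ref{lem:model}(1) says that all entries have positive order.

Call $a_{ij}$ \emph{bad} if $\ord(a_{ij})\leq c_{ij}$. Choose a bad entry $a_{il}$ of least order $\mu$, and write $r$, $u$ and $c$ for its filtration, degree and cohomological degree. Then $c\geq1$ since $\mu>0$. Since $\epsilon|u|<1$, either $r<c$, or $r=c$ and $u\geq0$.

The equation $\delta^2=0$ gives $da_{il}=\sum_j\pm a_{ij}a_{jl}$. Each term on the right has order greater than $\mu$. If one factor is bad this is because the other has positive order, and if neither is bad it is because $c_{ij}+c_{jl}=c+1$. Hence $a_{il}$ is a cocycle in $\gr^r\cD$. By Lemma \ref{lem:operations}(1) there is a $b$ of order $\geq\mu$ with $\ord(a_{il}-db)>\mu$.

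Replace $y_i$ by $y_i-by_l$. This is a change of basis, since if $i=l$ then $b\in F^1$ and $1-b$ is invertible. It preserves properties (1) and (2) of Lemma \ref{lem:model} because $b$ has positive order. Up to terms of order greater than $\mu$, its only effect on the matrix is to subtract $db$ from $a_{il}$. We have therefore removed one bad entry of order $\mu$ without creating any of order $\leq\mu$. The orders of bad entries lie in a fixed finite set, so the process terminates.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:vanishing}]
Number the basis so that $s_1=u_1=0$. Then $s_j\geq0$ and $|u_j|\leq D$ for all $j$. Take $P$ as in Lemma \ref{lem:gauge}, and give $\sum_jx_jy_j$ the order $\min_j(\ord(x_j)-s_j)$. In each bidegree this defines a complete filtration $P^{\geq\mu}$, indexed by $\mu\in\epsilon\Z$.

Let $d$ be the differential on $P$ for which all the $y_j$ are cocycles. Since
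$$\ord(a_{ij})+s_i-s_j>c_{ij}+s_i-s_j=1,$$
the difference $\delta-d$ raises order by more than $1$. Consequently the groups
$$E^\mu=\frac{\{x\in P^{\geq\mu}\mid\delta x\in P^{>\mu+1}\}+P^{>\mu}}{(P^{\geq\mu}\cap\delta P^{\geq\mu-1})+P^{>\mu}}$$
are unchanged if $\delta$ is replaced by $d$. For $d$ they make up $\bigoplus_jE_2(\cD)y_j$. In bidegree $(c,u)$ the coefficient of $y_j$ has bidegree $(c+s_j,u+u_j)$. By Lemma \ref{lem:operations}(2), all the $E^\mu$ therefore vanish when $c\geq1$ and $u\geq0$.

In such a bidegree, a cocycle of order $\geq\mu$ is thus the sum of a cocycle of order $>\mu$ and the coboundary of an element of order $\geq\mu-1$. Repeating this and using completeness, it is itself the coboundary of an element of order $\geq\mu-1$. This proves (1).

In particular this applies to $\delta y_1$, which has bidegree $(1,0)$ and order $>1$. So $\delta y_1=\delta x$, where $x=\sum_jx_jy_j$ has positive order. Since $s_j\geq0$ each $x_j$ has positive order, and since $x_j$ has degree $u_j$ it lies in $F^1$ unless $u_j<0$. By Lemma \ref{lem:model}(2) the cocycle $y_1-x$ represents the map required in (2).
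\end{proof}

\section{Synthetic spectra and the Hahn--Wilson conjecture}
\label{sec:syn}

\subsection{Synthetic spectra}
Let $\Syn$ be the $p$-localization of Pstr\k{a}gowski's category of $MU$-synthetic spectra, and let $\nu$ be the synthetic analogue functor. We use the following facts from \cite[Sections 4 and 6]{Pst}, identifying $p$-local $MU_*MU$-comodules with $BP_*BP$-comodules.
\begin{enumerate}
\item[(S1)] The spheres $S^{a,u}=\Sigma^{a-u}\nu S^u$ are compact generators. There is a map $\tau\colon S^{0,-1}\to S^{0,0}$, the $\tau$-inverted objects form the category of $p$-local spectra, and $\tau^{-1}\nu Z\simeq Z$. We call $\tau^{-1}X$ the \emph{realization} of $X$.
\item[(S2)] The cofibre of $\tau$ is a commutative algebra whose module category is $\Stable$. Here $\Sigma^{a,u}$ corresponds to $\Sigma^u[a-u]$, and $\nu Z/\tau$ corresponds to $BP_*Z$.
\item[(S3)] There is a $t$-structure for which $\nu Z\to\tau^{-1}\nu Z$ is always a connective cover.
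\item[(S4)] If $Z$ is an $MU$-module up to homotopy, then $\pi_{a,u}\nu Z$ is $\pi_aZ$ for $u\leq a$, and is zero for $u>a$.
\end{enumerate}
For a synthetic spectrum $X$ we regard $X/(\tau,p)$ as an object of $\cC$, and write
$$N(X)=N(X/(\tau,p))=\pi_{*,*}\big(X/(\tau,p,v_1,\ldots,v_n)\big).$$
The word \emph{complete} will mean complete at both $p$ and $\tau$. Completion is exact and does not change $X/(\tau,p)$.

\subsection{The finiteness condition}

\begin{defn}
A synthetic spectrum $X$ has \emph{fp-type $\leq n$} if it is complete, $H^{*,u}(X/(\tau,p))=0$ for $u\ll0$, and $N(X)$ is finite. We call $X$ \emph{narrow} if in addition $X/(\tau,p)$ is narrow.
\end{defn}

The objects of fp-type $\leq n$ form a thick subcategory closed under bigraded suspension.

\begin{example}\label{eg:narrow}
(i) By (S4) the object $\nu B$ is complete. Since $\nu B/(\tau,p)=\cB$, it is narrow.

(ii) The group $N(\nu H\Z_p)$ is an exterior algebra on $n$ generators, with degrees running from $0$ to $D$. Thus $\nu H\Z_p$ is narrow, and uses the full width allowed.
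\end{example}

\begin{thm}\label{thm:narrow}
Suppose $X$ is narrow, and that $N(X)$ has a basis of bidegrees $(s_1,u_1),\ldots,(s_m,u_m)$. Then $X$ has a filtration of length $m$ whose quotients are the objects $\Sigma^{u_i-s_i,u_i}\nu B$.
\end{thm}

\begin{proof}
Put $Y=X/(\tau,p)$, and argue by induction on $m$. By \eqref{eq:cells}, if $u$ is least with $H^{*,u}(Y)\neq0$ then $N^{*,u}(Y)=H^{*,u}(Y)$. So if $m=0$ then $Y=0$, and $X=0$ by completeness.

If $m>0$, suspend $X$ so that a basis element with least $s_i$ has bidegree $(0,0)$. Proposition \ref{prop:vanishing} gives a map $X\to\nu B/(\tau,p)$ which is surjective on $N$, and shows that
$$[X,\Sigma^{1,-j}\nu B/(\tau,p)]=\Ext^{j+1,j}(Y,\cB)=0\qquad(j\geq0).$$
Hence the group $[X,\Sigma^{1,-j}\nu B/\tau]$ is $p$-divisible. It is also a homotopy group of a $p$-complete spectrum, so it is zero.

For $j=0$ this group contains the obstruction to lifting our map to $\nu B/\tau$, and for $j\geq1$ it contains the obstruction to lifting from $\nu B/\tau^j$ to $\nu B/\tau^{j+1}$. As $\nu B$ is complete, we obtain a map $X\to\nu B$ which is surjective on $N$. Its fibre is narrow and has one basis element fewer.
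\end{proof}

\subsection{Cellularization}
For an integer $w$, let $X_{\geq w}\to X$ be the cellularization with respect to all spheres $S^{a,u}$ with $u\geq w$, and let $X_{<w}$ be its cofibre. This is the synthetic form of Voevodsky's slice filtration.

\begin{lemma}\label{lem:covers}
Let $X$ be a synthetic spectrum with $H^{*,u}(X/(\tau,p))$ finite for each $u$.
\begin{enumerate}
\item The groups $H^{*,*}(X_{\geq w}/(\tau,p))$ and $H^{*,*}(X_{<w}/(\tau,p))$ are the parts of $H^{*,*}(X/(\tau,p))$ in degrees $\geq w$ and $<w$ respectively.
\item The completion of $X_{\geq w}/X_{\geq w+1}$ is narrow.
\item If $N(X)$ vanishes in degrees $\geq w$, the completion of $X_{\geq w}$ is narrow.
\end{enumerate}
\end{lemma}

\begin{proof}
Since $H^{*,u}(A)=0$ for $u<0$, the first group in (1) vanishes in degrees $<w$. We have $\pi_{*,u}X_{<w}=0$ for $u\geq w$, and $\tau$ maps $\pi_{*,u+1}$ to $\pi_{*,u}$, so the second group vanishes in degrees $\geq w$. This proves (1).

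By \eqref{eq:cells}, the group $N(X_{\geq w}/X_{\geq w+1})$ is finite and lies in degrees from $w$ to $w+D$, which gives (2). In the same way $N(X_{\geq w})$ is finite in each degree and lies in degrees $\geq w$, while $N(X_{<w})$ lies in degrees $<w+D$. Under the hypothesis of (3), the long exact sequence shows that $N(X_{\geq w})$ also lies in degrees $<w+D$.
\end{proof}

\subsection{The main theorems}

\begin{thm}\label{thm:syn}
For any prime $p$ and any $n\geq0$, the following conditions on a synthetic spectrum $X$ are equivalent.
\begin{enumerate}
\item $X$ has fp-type $\leq n$.
\item $X$ has a finite filtration whose quotients are of the form $\Sigma^{a,u}\nu B$.
\item $X$ lies in the thick subcategory generated by the $\Sigma^{a,u}\nu B$.
\end{enumerate}
\end{thm}

\begin{proof}
Clearly (2) implies (3), and (3) implies (1) by Example \ref{eg:narrow}. Suppose (1) holds. By \eqref{eq:cells} and induction on $u$, each $H^{*,u}(X/(\tau,p))$ is finite, so Lemma \ref{lem:covers} applies. For $w\ll0$ the completion of $X_{\geq w}$ is $X$, and for $w\gg0$ it is narrow. The completed covers in between give a finite filtration of $X$ with narrow quotients, and we apply Theorem \ref{thm:narrow} to each of them.
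\end{proof}

\begin{thm}\label{thm:spectra}
A spectrum is a finite $B$-complex if and only if it is the realization of a synthetic spectrum of fp-type $\leq n$. It lies in $\Thick(B)$ if and only if it is a retract of such a realization.
\end{thm}

\begin{proof}
Realization is exact, so the realizations are finite $B$-complexes by Theorem \ref{thm:syn}.

For the converse we use induction on the length of a filtration. It suffices to treat the cofibre of a map $f\colon\Sigma^aB\to\tau^{-1}X$, where $X$ satisfies Theorem \ref{thm:syn}(2). Since $\Sigma^{0,j}\nu B=\Sigma^{-j}\nu(\Sigma^jB)$, property (S3) shows that the cofibre of $\Sigma^{0,j}\nu B\to\tau^{-1}\nu B$ lies in $\Syn_{\leq-j-1}$. Hence for large $j$ the cofibre of $\Sigma^{0,j}X\to\tau^{-1}X$ lies in $\Syn_{\leq-1}$. As $\nu(\Sigma^aB)$ is connective, $f$ lifts to a map $\nu(\Sigma^aB)\to\Sigma^{0,j}X$. The cofibre of the lift has fp-type $\leq n$ and realizes the cofibre of $f$.

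The finite $B$-complexes form a stable subcategory, so their retracts form $\Thick(B)$.
\end{proof}

Taking the lift to be $\nu Z$ gives the statement with which we began.

\begin{cor}\label{cor:anss}
Let $Z$ be bounded below and $p$-complete. If the total group $H^{*,*}(BP_*/I\otimes^L_{BP_*}BP_*Z)$ is finite, then $Z$ is a finite $B$-complex.
\end{cor}

\begin{proof}
The group in the statement is $N(\nu Z)$. Since $Z$ is bounded below it is $MU$-nilpotent complete, so $\nu Z$ is $\tau$-complete \cite[Appendix A]{BHS}. The cobar complex of $BP_*Z$ is bounded below in degree and consists of derived $p$-complete groups. Hence $\nu Z/\tau$ is $p$-complete, and $\nu Z$ has fp-type $\leq n$.
\end{proof}

\begin{remark}
One cannot use only the lifts $\nu Z$ in Theorem \ref{thm:spectra}. At $p=2$ the spectrum $ko$ lies in the thick subcategory generated by $ku$. However $\eta$ is not nilpotent on its Adams--Novikov $E_2$-term, so $\nu ko$ is not finitely built from $\nu ku$.
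\end{remark}

\section{Consequences for cohomology theories}
\label{sec:theories}

We will use two standard facts. First, $H\Z_p=B/(v_1,\ldots,v_n)$ is a finite $B$-complex, and hence so is any spectrum whose total homotopy is a finitely generated $\Z_p$-module. In particular, connective covers of finite $B$-complexes are finite $B$-complexes. Second, on $MU_{(p)}$-modules the finite localization $L_n^f$ is localization away from the ideal $I$ (see \cite{GMay} and \cite{HoveyCSC}).

\subsection{Modules over complex cobordism}

\begin{cor}\label{cor:MU}
Every $MU$-module of fp-type $\leq n$ is a finite $B$-complex.
\end{cor}

\begin{proof}
Let $Z$ be the module, and let $F$ be a finite spectrum of type $n+1$. The compact $MU_{(p)}$-modules $MU\sm F$ and $MU_{(p)}/I$ both generate the $L_n^f$-acyclic modules, so they generate the same thick subcategory. Hence $Z/(p,v_1,\ldots,v_n)$ has finite homotopy.

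Write $v_0=p$ and $Z_h=Z/(v_0,\ldots,v_{h-1})$. Then $(\pi_*Z_h)/v_h$ embeds in $\pi_*Z_{h+1}$. Downward induction on $h$ and Nakayama's lemma, in its graded form for $h>0$ and its complete form for $h=0$, show that $\pi_*Z$ is finitely generated over $\Z_p[v_1,\ldots,v_n]$. Since $BP_*Z$ is the extended comodule on $\pi_*Z$, the group in Corollary \ref{cor:anss} is the Koszul homology $\Tor_*^{BP_*}(BP_*/I,\pi_*Z)$, which is therefore finite.
\end{proof}

\subsection{Higher real $K$-theories}
Let $p=2$, let $G$ be a nontrivial cyclic $2$-group, and let $R$ be the $2$-completion of the Hill--Hopkins--Ravenel spectrum $\BPG$. Put $n=m|G|/2$. Carrick and Hill \cite{CH} prove that for each subgroup $H$ the fixed point spectrum $R^H$ has fp-type $n$, and that the fibre of $R^H\to R^{hH}$ is bounded above. The following answers the first question in their paper, along the lines they suggest.

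\begin{cor}
For every subgroup $H$ of $G$, the spectrum $R^H$ lies in $\Thick(B)$.
\end{cor}

\begin{proof}
Consider the spectra whose homotopy groups are finitely generated $\Z_2$-modules and whose connective covers lie in $\Thick(B)$. They form a thick subcategory $\mathcal T$. By Corollary \ref{cor:MU} it contains the underlying spectrum of $R$.

For $1\leq i\leq n$ let $x_i=N_{C_2}^G\bar v_i$, where $\bar v_i$ is the generator coming from the Real Brown--Peterson spectrum. Let $\Gamma R\to R\to L$ be the cofibre sequence of $\MUG$-modules in which $\Gamma R$ is the stable Koszul complex on $x_1,\ldots,x_n$. The underlying class of $x_i$ is congruent to $v_i^{|G|/2}$ modulo $(2,v_1,\ldots,v_{i-1})$, so the underlying homotopy of $R$ is finitely generated over $\Z_2[x_1,\ldots,x_n]$. Its local cohomology is thus bounded above and finitely generated in each degree. It follows that the underlying spectrum of $L$ lies in $\mathcal T$, and that $R^{hH}\to L^{hH}$ has bounded above fibre.

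The geometric fixed points of $\bar v_i$ lie in $\pi_{2^i-1}H\mathbb F_2=0$. Hence the ring $\MUG_{(2)}[x_i^{-1}]$ has contractible geometric fixed points for every nontrivial subgroup. Equivalently, the Euler class of a faithful complex character $\chi$ is nilpotent in it. Since $L$ is a finite extension of modules over these rings, the Euler class acts nilpotently on $L$. So $L^H\simeq L^{hH}$, and $L$ is a retract of $S(j\chi)_+\sm L$ for some $j$.

The sphere $S(j\chi)$ is a finite free $H$-complex, so $L^H$ lies in $\mathcal T$. Finally $R^H$ is bounded below, has finite type, and agrees with $L^H$ in high degrees.
\end{proof}

\subsection{Periodic theories}
Many periodic theories are defined by descent, and the descent filtration provides the synthetic lift.

\begin{cor}\label{cor:descent}
Let $Z=\holim_iZ_i$. Suppose each $Z_i$ admits, up to homotopy, a module structure over a $p$-local complex oriented commutative ring spectrum in whose coefficients $I$ generates the unit ideal. Suppose also that for each $u$, multiplication by $p$ on $\bigoplus_s\lim^s_i\pi_uZ_i$ has finite kernel and cokernel. Then the connective cover of $Z_p^\wedge$ is a finite $B$-complex.
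\end{cor}

\begin{proof}
Let $X=\holim_i\nu Z_i$. By (S4) this is $\tau$-complete, and the spectrum of maps from $S^{0,u}$ to $X$ is the limit of the $u$-connective covers of the $Z_i$. This limit agrees with $Z$ in degrees above $u$, before and after $p$-completion. Letting $u$ tend to $-\infty$, we see that the completion of $X$ has realization $Z_p^\wedge$. We also see that $H^{s,u}(X/\tau)=\lim^s_i\pi_uZ_i$, so that Lemma \ref{lem:covers} applies.

Each group $N(\nu Z_i)=\Tor_*^{BP_*}(BP_*/I,\pi_*Z_i)$ is zero, and reduction modulo $(\tau,I)$ preserves limits. Hence $N(X)=0$, and the completion of $X_{\geq-1}$ is narrow. Its realization $Z'$ is a finite $B$-complex.

The groups $H^{s,u}(X_{<-1}/(\tau,p))$ vanish unless $s\geq-1$ and $u\leq-2$. So $\pi_{a,*}(X_{<-1}/(\tau,p))=0$ for $a\geq0$, and the same follows for the completion of $X_{<-1}$. Therefore $Z'\to Z_p^\wedge$ is an equivalence on connective covers.
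\end{proof}

\begin{example}\label{eg:sphere}
Suppose $n\geq1$, $p>n+1$ and $2p>n^2+1$. The $K(n)$-local sphere is the limit of its Morava $E$-theory resolution, and the groups in Corollary \ref{cor:descent} are the continuous cohomology groups $H^s(\mathbb G_n;\pi_uE_n)$ \cite{DH}. These vanish unless $s\leq n^2$ and $2p-2$ divides $u$, so the descent spectral sequence collapses.

Consequently the connective cover of $L_{K(n)}S^0$ is a finite $B$-complex provided that the homotopy groups of $L_{K(n)}S^0$ are finitely generated over $\Z_p$. This is known by calculation for $n\leq2$ (see \cite[Section 15]{HS}), and for all $n$ it is the main theorem of the preprint \cite{OAIfinite}. In contrast with resolutions by Morava $E$-theory, every spectrum in the resulting resolution has finite type.
\end{example}

\begin{example}
Suppose $n=2$ and $p\geq5$, and let $F$ be the mod $p$ Moore spectrum. The homotopy groups of $L_1F$ and $L_{K(2)}F$ are finite, and so are those of $L_1L_{K(2)}F$ by chromatic splitting \cite{SY,Behrens}. Hence those of $L_2F$ are finite. The $E(2)$-based Adams spectral sequence of $F$ collapses and has finitely many nonzero lines, so Corollary \ref{cor:descent} applies to the $E(2)$-resolution of the sphere. Localizing again, we find that the $p$-completion of $L_2S^0$ has a finite filtration whose quotients are suspensions of the $p$-completion of $L_2BP\langle2\rangle$.
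\end{example}

\begin{example}
Let $\mathfrak X$ be a proper formal scheme over $\Z_p$ with a sheaf of even weakly periodic ring spectra refining its structure sheaf, and suppose the formal group has height $\leq n$. Coherent cohomology is finitely generated, so the connective cover of the global sections is a finite $B$-complex. This includes the topological automorphic forms of Behrens and Lawson \cite{BL} for compact Shimura varieties at sufficiently fine level.
\end{example}

\subsection{The Universal Coefficient Theorem}
We return to duality. For a spectrum $E$, let $WE$ be the Brown--Comenetz dual of the fibre of $E\to L_n^fE$. Mahowald and Rezk \cite{MR} show that $E\simeq WWE$ when $E$ has fp-type $\leq n$, and that $WB\simeq\Sigma^{D+n+1}B$. Together with Theorem \ref{thm:syn} this has the following formal consequence.

\begin{cor}
Let $E$ be the realization of a synthetic spectrum of fp-type $\leq n$. There are integers $a_1,\ldots,a_m$ such that $E$ has a filtration with quotients $\Sigma^{a_i}B$, and $WE$ has one with quotients $\Sigma^{D+n+1-a_i}B$ in the opposite order. If $X$ is a spectrum with $B_*(X)$ an $I$-power torsion module, then
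$$E^q(X)\cong\Hom\big((WE)_q(X),\Z/p^\infty\big),$$
compatibly with these filtrations.
\end{cor}

\begin{proof}
The first statement holds because $W$ is exact and contravariant. The hypothesis on $X$ says that $L_n^fB\sm X\simeq0$, and hence $L_n^f(WE)\sm X\simeq0$. The function spectrum $F(X,E)\simeq F(X,WWE)$ is therefore the Brown--Comenetz dual of $WE\sm X$, naturally in $E$.
\end{proof}

Thus for these theories the Universal Coefficient Theorem is assembled from finitely many copies of the one in \cite{DG}.

\subsection{Variations}
By \cite{Pst}, the $p$-complete cellular motivic spectra over $\mathbb C$ are the $p$-complete even synthetic spectra. If $X$ is even then every degree $u$ arising in the proof of Theorem \ref{thm:syn} is even. The theorem therefore holds in the cellular $\mathbb C$-motivic category, with the motivic truncated Brown--Peterson spectrum as generator.

For ordinary spectra, Theorem \ref{thm:spectra} turns the Hahn--Wilson conjecture into the question of whether every spectrum of fp-type $\leq n$ is a retract of one with a synthetic lift of fp-type $\leq n$. The answer is yes for $n\leq1$ by \cite{LP}, and no for $n=2$ and large $p$ by \cite{OAIcounter}. We do not decide here whether there are counterexamples at the remaining primes and heights.

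\begin{thebibliography}{99}

\bibitem{AL} V. Angeltveit and J. A. Lind, \emph{Uniqueness of $\BPn$}, J. Homotopy Relat. Struct. 12 (2017), 17--30.

\bibitem{Behrens} M. Behrens, \emph{The homotopy groups of $S_{E(2)}$ at $p\geq5$ revisited}, Adv. Math. 230 (2012), 458--492.

\bibitem{BL} M. Behrens and T. Lawson, \emph{Topological automorphic forms}, Mem. Amer. Math. Soc. 204 (2010), no. 958.

\bibitem{Beilinson} A. A. Beilinson, \emph{Coherent sheaves on $\mathbb P^n$ and problems of linear algebra}, Funct. Anal. Appl. 12 (1978), 214--216.

\bibitem{BHS} R. Burklund, J. Hahn and A. Senger, \emph{On the boundaries of highly connected, almost closed manifolds}, Acta Math. 231 (2023), 205--344.

\bibitem{CH} C. Carrick and M. A. Hill, \emph{On higher real $K$-theories and finite spectra}, arXiv:2507.07051.

\bibitem{DG} D. M. Davis and J. P. C. Greenlees, \emph{Gorenstein duality and Universal Coefficient Theorems}, arXiv:2206.11391.

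\bibitem{DH} E. S. Devinatz and M. J. Hopkins, \emph{Homotopy fixed point spectra for closed subgroups of the Morava stabilizer groups}, Topology 43 (2004), 1--47.

\bibitem{GM} W. M. Goldman and J. J. Millson, \emph{The deformation theory of representations of fundamental groups of compact K\"ahler manifolds}, Publ. Math. IH\'ES 67 (1988), 43--96.

\bibitem{GMay} J. P. C. Greenlees and J. P. May, \emph{Completions in algebra and topology}, Handbook of algebraic topology, North-Holland, 1995, 255--276.

\bibitem{HoveyCSC} M. Hovey, \emph{Bousfield localization functors and Hopkins' chromatic splitting conjecture}, Contemp. Math. 181 (1995), 225--250.

\bibitem{HoveyComod} M. Hovey, \emph{Homotopy theory of comodules over a Hopf algebroid}, Contemp. Math. 346 (2004), 261--304.

\bibitem{HS} M. Hovey and N. P. Strickland, \emph{Morava $K$-theories and localisation}, Mem. Amer. Math. Soc. 139 (1999), no. 666.

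\bibitem{Lee} D. J. Lee, \emph{Uniqueness of $p$-local truncated Brown--Peterson spectra}, arXiv:2405.00889.

\bibitem{LP} D. J. Lee and P. Pstr\k{a}gowski, \emph{The monochromatic Hahn--Wilson conjecture}, arXiv:2410.08029.

\bibitem{HA} J. Lurie, \emph{Higher algebra}, 2017.

\bibitem{MR} M. Mahowald and C. Rezk, \emph{Brown--Comenetz duality and the Adams spectral sequence}, Amer. J. Math. 121 (1999), 1153--1177.

\bibitem{OAIcounter} OpenAI, \emph{Counterexamples to the Hahn--Wilson conjecture at height two}, preprint, September 2026, \texttt{github.com/openai/math}.

\bibitem{OAIfinite} OpenAI, \emph{Finite generation for the $K(n)$-local sphere}, preprint, September 2026, \texttt{github.com/openai/math}.

\bibitem{Pst} P. Pstr\k{a}gowski, \emph{Synthetic spectra and the cellular motivic category}, Invent. Math. 232 (2023), 553--681.

\bibitem{Ravenel} D. C. Ravenel, \emph{Complex cobordism and stable homotopy groups of spheres}, Academic Press, 1986.

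\bibitem{SY} K. Shimomura and A. Yabe, \emph{The homotopy groups $\pi_*(L_2S^0)$}, Topology 34 (1995), 261--289.

\end{thebibliography}
\end{document}
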